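\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\swapnumbers
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{remarks}[equation]{Remarks}

\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\sech}{sech}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Cyl}{\mathbf{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fg}{\mathfrak{g}}
\renewcommand{\epsilon}{\varepsilon}

\title{A single metric on $\R^{8+\ell}$ for which every closed $K\subset\R^{\ell}$\\
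is the singular set of an area minimizing hypersurface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent For each $\ell\ge 1$ we construct one Riemannian metric on $\R^{8+\ell}$, arbitrarily close to the Euclidean
metric, such that every closed subset of $\R^{\ell}$ is, up to translation, the singular set of an entire hypersurface which
is area minimizing and strictly stable for that metric. The metric can be taken in any non-quasianalytic Denjoy--Carleman
class $\{k!\,m_{k}^{k}\}$ with $m_{k}$ nondecreasing, and hence in all Gevrey classes of order $>1$ at once. In the examples
of Simon, which Liu has shown to be minimizing, the metric is $C^{\infty}$ and depends on the set.

\noindent The proof is based on solutions of the symmetric minimal surface equation for metrics which are invariant under
a group of translations transverse to the singular set. The case of real analytic metrics is not settled here.
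\end{abstract}

\section*{Introduction}

The singular set of an area minimizing hypersurface in a manifold of dimension $8+\ell$ has dimension at most
$\ell$~\cite{Fed70} and is countably $\ell$-rectifiable~\cite{Sim95,NV20}. Simon~\cite{Sim23} proved that for each closed
$K\subset\R^{\ell}$ there is a $C^{\infty}$ metric on $\R^{8+\ell}$, close to the Euclidean one, which admits a strictly stable
minimal hypersurface with singular set $\{0\}\times K$. Liu~\cite{Liu26} recently showed that these hypersurfaces can be
taken to be area minimizing. There are related constructions in higher codimension~\cite{Liu21}, for accumulating conical
singularities~\cite{HS26a}, and for mean curvature flow~\cite{Tsi26}. In all of these the metric is designed for the given
set, and the regularity asserted for it is $C^{\infty}$. On the other hand, for the Euclidean metric there are rigidity
theorems near cylindrical singularities: the unique continuation theorem of Sz\'ekelyhidi~\cite{Sze21}, and the analyticity
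theorem of Halavati and Spolaor~\cite{HS26b} for singular sets without holes.

This leaves two questions. How many different singular sets can a fixed metric admit? And how close to analytic can such a
metric be? We show that \emph{one metric admits all of them}, and that \emph{this metric can be chosen in any
non-quasianalytic class} of the form described in \S\ref{notation}. For instance, its derivatives of order $k$ can be
bounded by $\tau\,k!\,(\log(e+k))^{sk}$ for any given $s>1$ and $\tau>0$. The statement we prove is false in every
quasianalytic class (Remark~\ref{rems}\,(3)). This does not exclude examples of a different kind, and the question raised
in~\cite{Sim23} for real analytic metrics is not answered here.

The shape of our hypersurfaces is the one introduced in~\cite{Sim23}: the slice over $y\in\R^{\ell}$ is close to the Simons
cone if $y\in K$, and close to a very small Hardt--Simon leaf otherwise. There are two new ingredients. First, we do not
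cut off an exact solution. We add a large absorbing potential to the linearized equation and then reproduce the resulting
term, up to a small relative error, by a change of metric which is analytic along the regular part of the hypersurface. The
Denjoy--Carleman condition is what allows the leaves to shrink to a point in finite distance. Second, the metrics so
obtained are invariant under four translations transverse to $\R^{\ell}$, and we show by an algebraic formula that metrics
of this kind can be patched together without losing minimality. The hypersurfaces belonging to different sets $K$ can then
be placed along a Cantor set of translates, although they intersect one another. To prove that they are minimizing we use a
sub-calibration in the sense of De Philippis and Paolini~\cite{DP09}. The idea of applying this method to hypersurfaces of
Simon's type is due to Liu~\cite{Liu26}.

The main theorem is stated in \S\ref{notation}. In \S\ref{outline} it is deduced from an existence theorem and a criterion
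for minimality. The criterion is proved in \S\ref{minimizing}. The existence theorem is proved in \S\ref{existence}, after
the preparations of \S\S\ref{radial}--\ref{approx}.

\section{Notation and Statement of Main Theorem}\label{notation}

We fix $\ell\ge1$, write points of $\R^{8+\ell}=\R^{4}\times\R^{4}\times\R^{\ell}$ as $(x,\xi,y)$, and put $r=|x|$,
$\rho=|\xi|$. The Euclidean metric is $g_{0}$, and
\[
\Cyl=\{(x,\xi,y):|x|=|\xi|\}
\]
is the product of the Simons cone with $\R^{\ell}$. If $M$ is a smooth embedded hypersurface, $\sing M$ is the set of points
of $\overline M$ near which $\overline M$ is not a smooth embedded hypersurface. We write $|D^{k}f|$ for the largest absolute
value of a partial derivative of order $k$ of a component of $f$, and $A\approx B$ if $A/B$ lies between two positive
constants.

Throughout, $(m_{k})$ is a given sequence with
\begin{equation}\label{DC}
1=m_{0}\le m_{1}\le m_{2}\le\cdots,\qquad \sum_{k=1}^{\infty}\frac1{k\,m_{k}}<\infty,
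\end{equation}
and
\[
\|f\|=\sup_{k\ge0}\,\frac{\sup|D^{k}f|}{k!\,m_{k}^{k}}.
\]
By the Denjoy--Carleman theorem \cite[Theorem 1.3.8]{Hor90}, convergence of the series in~\eqref{DC} says exactly that the
class defined by the sequence $k!\,m_{k}^{k}$ is not quasianalytic.

\begin{theorem}[Main Theorem]\label{main}
Assume \eqref{DC} and let $\tau>0$. There is a metric $g$ on $\R^{8+\ell}$, with
\[
\|g-g_{0}\|<\tau,\qquad g=g_{0}\ \text{ outside }\{r<\tau,\ \rho<\tau\},
\]
which has the following property. For every closed $K\subset\R^{\ell}$ and every $\epsilon>0$ there are a point $p\in\R^{4}$
with $|p|<\epsilon$ and a smooth oriented embedded hypersurface $M\subset\R^{8+\ell}$ such that:
\begin{itemize}
\item[\rm(i)] $\overline M$ is the boundary of an open set which minimizes perimeter in $(\R^{8+\ell},g)$, and $M$ is strictly
stable;
\item[\rm(ii)] $\sing M=\{p\}\times\{0\}\times K$, and the tangent cone at each singular point is $\Cyl$;
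\item[\rm(iii)] $M$ coincides with $\Cyl+(p,0,0)$ in $\{\rho>\epsilon\}$.
\end{itemize}
\end{theorem}

\noindent\textbf{Note:} In (i) the competitors are all sets which differ from the given one in a bounded set. By the
decomposition theorem \cite[4.5.17]{Fed69}, $M$ is then also mass minimizing as an integral current. Strict stability means
that, for some $c>0$ and all $\zeta\in C^{\infty}_{c}(\R^{8+\ell})$,
\begin{equation}\label{stab}
c\int_{M}\bigl(|\nabla_{M}\zeta|^{2}+(|x-p|+|\xi|)^{-2}\zeta^{2}\bigr)\le
\int_{M}\bigl(|\nabla_{M}\zeta|^{2}-(|A_{M}|^{2}+\Ric(\nu,\nu))\zeta^{2}\bigr),
\end{equation}
where the geometric quantities are those of $g$.

\begin{remarks}\label{rems}
\textbf{(1)} In the single manifold $(\R^{8+\ell},g)$, every number in $[0,\ell]$ is the Hausdorff dimension of the singular
set of an area minimizing hypersurface. This is the full range allowed by~\cite{Fed70}. The choice $m_{k}=(\log(e+k))^{2}$
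puts $g$ in every Gevrey class of order $>1$.

\textbf{(2)} The dimensions $N+1+\ell$, $N\ge7$, considered in~\cite{Sim23} are all covered: regard $K$ as a subset of
$\R^{\ell+N-7}$.

\textbf{(3)} The theorem fails whenever the series in~\eqref{DC} diverges. In that case quasianalyticity forces $g=g_{0}$.
Then (ii), (iii) and analytic continuation give $\overline M\supset\Cyl+(p,0,0)$, so only $K=\R^{\ell}$ can occur.
\end{remarks}

\section{The Symmetric Minimal Surface Equation for Metrics Independent of $x$}\label{SME}

A function on $\R^{4}\times\R^{\ell}$ is called \emph{symmetric} if it depends on the first variable only through its length.
We regard such a function as a function of $(x,y)$ or of $(\xi,y)$, as convenient. For symmetric $u=u(x,y)\ge0$ let
\[
SG(u)=\{(x,\xi,y):\rho=u(x,y)>0\}.
\]
As in~\cite{Sim23}, $SG(u)$ is minimal for $g_{0}$ if and only if $u$ solves the symmetric minimal surface equation (SME)
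\[
\cM(u):=\Delta u-\frac{D^{2}u(Du,Du)}{1+|Du|^{2}}-\frac3u=0.
\]
For positive symmetric functions $\kappa,a$ of $(\xi,y)$ we consider the metric
\[
\fg(\kappa,a)=\bigl(a^{2}\kappa^{-\ell-3}\bigr)^{1/(\ell+7)}\bigl(dx^{2}+\kappa\,(d\xi^{2}+dy^{2})\bigr).
\]
On a hypersurface with Euclidean unit normal $\nu$, its area element is
$a\,(\kappa|\nu_{x}|^{2}+|\nu_{\xi}|^{2}+|\nu_{y}|^{2})^{1/2}$ times the Euclidean one. The metric is
$O(4)\times O(4)$-invariant, so an invariant hypersurface is minimal as soon as it is stationary for invariant variations. We
use this in two ways.

First let $\kappa=e^{f}$ and $a=e^{f/4}$. The area of $SG(u)$ is a constant multiple of $\int a\,u^{3}V\,dx\,dy$, where
$V=(1+\kappa|D_{x}u|^{2}+|D_{y}u|^{2})^{1/2}$ and $f$ is evaluated at $\rho=u(x,y)$. With $D^{\kappa}u=(\kappa D_{x}u,D_{y}u)$,
the Euler--Lagrange equation is $\cM(u,f)=0$, where
\begin{equation}\label{Muf}
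\cM(u,f)=\kappa\Delta_{x}u+\Delta_{y}u-\frac{D^{2}u(D^{\kappa}u,D^{\kappa}u)}{V^{2}}-\frac3u
+\Bigl(\frac{\kappa|D_{x}u|^{2}}{2V^{2}}-\frac14\Bigr)\bigl(f_{\rho}-D_{y}u\cdot D_{y}f\bigr).
\end{equation}
Thus $\cM(u,0)=\cM(u)$. The exponent $\frac14$ was chosen so that on the cone the derivatives of $f$ do not appear to first
order: for $|f|\le 1$,
\begin{equation}\label{on-cone}
\cM(r,f)=3f/r+O\bigl(f^{2}/r+|f||Df|\bigr).
\end{equation}

Second, consider a hypersurface $\{r^{2}=W(\xi,y)\}$, where $W$ is smooth and symmetric, may take negative values, and
satisfies $4\kappa W+|DW|^{2}>0$. Where $W>0$ put $v=W^{1/2}$. The area is a multiple of
$\int a\,v^{3}(\kappa+|Dv|^{2})^{1/2}\,d\xi\,dy$. In terms of
\[
P=a\,(4\kappa W+|DW|^{2})^{-1/2},
\]
the Euler--Lagrange equation reads $\dv(Pv^{3}DW)=\frac32Pv\,(4\kappa W+|DW|^{2})$. Since $Dv^{3}=\frac32v\,DW$, it reduces to
\begin{equation}\label{WP}
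\dv(P\,DW)=6\kappa P.
\end{equation}
This can be solved for the metric. Given symmetric functions $W$ and $P>0$, define
\begin{equation}\label{gWP}
\fg[W,P]=\fg(\kappa,a),\qquad\kappa=\frac{\dv(P\,DW)}{6P},\qquad a=P\,(4\kappa W+|DW|^{2})^{1/2},
\end{equation}
assuming that $\kappa$ and $4\kappa W+|DW|^{2}$ are positive. Then $\{r^{2}=W\}$ is minimal for $\fg[W,P]$; at the points
where $W=0$ this follows by continuity. Note that $\fg[W,P]$ is an analytic function of the 2-jet of $W$ and the 1-jet of $P$.

\section{Proof of the Main Theorem}\label{outline}

We first replace $(m_{k})$ by a smaller and more regular sequence. Let $\omega_{0}(s)=1/m_{k}$ for $\log k\le s<\log(k+1)$, and
$\omega_{0}(s)=1/m_{1}$ for $s<0$. By~\eqref{DC}, $\omega_{0}$ is nonincreasing and integrable on $(0,\infty)$. If
$s_{i}\to\infty$ fast enough, then $\omega_{1}(s)=\sum_{i}\omega_{0}(\max\{s,s_{i}\})$ is bounded and has the same two
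properties, and $\omega_{1}/\omega_{0}\to\infty$ as $s\to\infty$. The convolution $\omega=\omega_{1}*\sech$ is positive,
nonincreasing and holomorphic in a strip, and
\begin{equation}\label{omega}
\omega\ge\omega_{1},\qquad\int_{0}^{\infty}\omega<\infty,\qquad|\omega'|\le\omega,\qquad
|\omega(s+w)|\le C\omega(s)\ \text{ for complex }|w|\le1.
\end{equation}
Put $n_{k}=1/\omega(\log k)$ for $k\ge1$, and $n_0=1$. Then for $k\ge 1$
\[
n_{k}\le n_{k+1}\le(1+\tfrac1k)n_{k},\qquad\sum\frac1{k\,n_{k}}<\infty,\qquad\frac{n_{k}}{m_{k}}\to0.
\]

We call a family of functions \emph{tame} if $|D^{k}f|\le C^{k+1}k!\,n_{k}^{k}$ for all $k\ge0$, with one constant $C$ for the
whole family. We call it \emph{uniformly analytic} on given sets if its members extend holomorphically, with a common bound,
to the complex balls of a fixed radius about the points of those sets. Tameness is preserved by sums, products and
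differentiation, and by composition on either side with uniformly analytic maps. (Since $n_{k}$ is nondecreasing, the bounds
of orders $\le k$ imply Cauchy estimates with radius $1/(Cn_{k})$, so the usual majorant estimates apply.) By
\cite[Theorem 1.3.5]{Hor90} we can fix a tame function
\[
\chi:\R\to[0,1],\qquad\chi=1\text{ on }(-\infty,1],\qquad\chi=0\text{ on }[2,\infty).
\]
Finally, for functions defined on a whole Euclidean space,
\begin{equation}\label{tame-conv}
\text{if $\{f_{i}\}$ is tame and $\sup|f_{i}|\to0$, then $\|f_{i}\|\to0$.}
\end{equation}
Indeed each derivative tends uniformly to zero by interpolation, and $C^{k+1}(n_{k}/m_{k})^{k}\to0$.

Next we describe the shape of our hypersurfaces. Let $I_{x}$ be the orthogonal projection of $\R^{4+\ell}$ onto
$\R^{4}\times\{0\}$, and let $\cJ$ be the compact set of pairs $(q,B)$ of the form
\begin{equation}\label{J}
\begin{gathered}
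q=\sqrt\alpha\,e,\qquad B=3(1+\alpha)(1-\beta)\,e\otimes e+\beta\,(I_{x}-e\otimes e),\\
e\in\mathbb S^{3}\times\{0\},\qquad0\le\alpha\le1,\qquad\tfrac13(2+\alpha)\le\beta\le1.
\end{gathered}
\end{equation}
We shall see in \S\ref{radial} that $(Du,uD^{2}u)\in\cJ$ when $SG(u)$ is the cone or a Hardt--Simon leaf. A symmetric
Lipschitz function $u$ on $\R^{4+\ell}$ is called \emph{$\delta$-admissible} if $\frac12r\le u\le r+1$, if $u$ is smooth on
$\{u>0\}$, and if $(Du,uD^{2}u)$ is within distance $\delta$ of $\cJ$ at each point of $\{u>0\}$. For small $\delta$ this
implies
\begin{equation}\label{mono}
|Du|\le2,\qquad\tfrac12\le u\,u_{r}/r\le2,
\end{equation}
because $uD_{x}^{2}u$ equals $u\,u_{r}/r$ on a three-dimensional subspace of $\R^{4}$, and this subspace meets $e^{\perp}$.

Let $\cD$ be the set of functions $d:\R^{\ell}\to[0,1]$ with Lipschitz constant at most $1$. The main theorem will follow from
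the next two results.

\begin{theorem}\label{ex}
Let $\delta>0$. To each $d\in\cD$ one can assign symmetric functions $u_{d}$ and $f_{d}$ on $\R^{4+\ell}$, with $u_{d}=r$ and
$f_{d}=0$ when $d\equiv0$, so that the following hold with constants independent of $d$.
\begin{itemize}
\item[\rm(i)] $u_{d}$ is $\delta$-admissible, and $SG(u_{d})$ is minimal for $g_{d}=\fg(e^{f_{d}},e^{f_{d}/4})$.
\item[\rm(ii)] $|u_{d}-r|\le C(r+d(y))^{2}$. Also $u_{d}(0,y)\ge c(t)>0$ whenever $d(y)\ge t>0$.
\item[\rm(iii)] The family $\{f_{d}\}$ is tame. For each $t\in(0,1)$, the $f_{d}$ are uniformly analytic on
$\{t\le\rho\le1/t\}$ and the $u_{d}$ are uniformly analytic on $\{t\le u_{d}\le1/t\}$.
\item[\rm(iv)] $\sup|u_{d}-u_{d'}|+\sup|f_{d}-f_{d'}|\to0$ as $\sup|d-d'|\to0$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{crit}
There is $\delta_{0}=\delta_{0}(\ell)>0$ with the following property. Suppose that $u$ is $\delta_{0}$-admissible, that $g$ is a
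smooth metric with $|D^{k}(g-g_{0})|\le\delta_{0}$ for $k\le2$ and $g=g_{0}$ outside $\{r\le1,\ \rho\le1\}$, and that $SG(u)$
is minimal for $g$. Then $\{\rho<u\}$ minimizes perimeter for $g$, and $M=SG(u)$ satisfies \eqref{stab} with $p=0$.
\end{theorem}

We take $\delta_0$ small enough for \eqref{mono} to hold, and apply Theorem~\ref{ex} with $\delta=\frac12\delta_{0}$. The
following lemma passes from one of the resulting solutions to a nearby one across a shell $t\le\rho\le2t$.

\begin{lemma}\label{transition}
Fix $t\in(0,\frac1{10})$. If $d,d'\in\cD$ and $\sup|d-d'|$ is small enough, depending on $t$, then there are a
$\delta_{0}$-admissible function $\hat u$ lying between $u_{d}$ and $u_{d'}$, and a metric $\hat g$ on $\R^{8+\ell}$ independent
of $x$, such that $SG(\hat u)$ is minimal for $\hat g$ and
\[
(SG(\hat u),\hat g)=\begin{cases}(SG(u_{d}),g_{d})&\text{in }\{\rho\ge2t\},\\
(SG(u_{d'}),g_{d'})&\text{in }\{\rho\le t\}.\end{cases}
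\]
The differences $\hat g-g_{d}$ form a tame family, and $\sup|\hat g-g_{d}|\to0$ as $\sup|d-d'|\to0$.
\end{lemma}

\begin{proof}
Constants here may depend on $t$. Let $b_{d}(y)=u_{d}(0,y)$. By~\eqref{mono} we can write $SG(u_{d})=\{r^{2}=W_{d}(\xi,y)\}$,
where $W_{d}$ is defined for $\rho\ge b_{d}(y)$, $\rho>0$. On $\{t/4\le u_{d}\le4t\}$ the functions $u_{d}$ are uniformly
analytic and even in $r$. Hence they are uniformly analytic functions of $(r^{2},y)$, and by~\eqref{mono} their derivative with
respect to $r^{2}$ lies between $1/(4u_{d})$ and $1/u_{d}$. By the inverse function theorem there is $c_{1}>0$ such that
$W_{d}$ continues to a uniformly analytic function on
\[
O_{d}=\{t/2<\rho<3t,\ \rho>b_{d}(y)-4c_{1}\},
\]
with positive lower bounds for $\partial_{\rho}W_{d}$ and for $4e^{f_{d}}W_{d}+|DW_{d}|^{2}$. We take $c_{1}$ small compared
with $t$ and with the radius of analyticity. Let $P_{d}=e^{f_{d}/4}(4e^{f_{d}}W_{d}+|DW_{d}|^{2})^{-1/2}$. Equation~\eqref{WP}
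holds where $W_{d}>0$, and so on all of $O_{d}$ by analytic continuation. Thus $g_{d}=\fg[W_{d},P_{d}]$ on $O_{d}$.

By \ref{ex}\,(iv) we may assume $|b_{d}-b_{d'}|<c_{1}$. Both pairs $(W_d,P_d)$, $(W_{d'},P_{d'})$ are then defined on
$O=\{t/2<\rho<3t,\ \rho>b_{d}-3c_{1}\}$. As $\sup|d-d'|\to0$, the difference $W_{d'}-W_{d}$ tends uniformly to zero where both
terms are nonnegative. By uniform analyticity and Vitali's theorem it tends uniformly to zero on $O$, together with each of
its derivatives. The same then holds for $P_{d'}-P_{d}$.

With $\zeta=\chi(\rho/t)$ put
\[
\hat W=W_{d}+\zeta\,(W_{d'}-W_{d}),\qquad\hat P=P_{d}+\zeta\,(P_{d'}-P_{d}),\qquad g^{*}=g_{d}+\zeta\,(g_{d'}-g_{d}),
\]
and define
\[
\hat g=g^{*}+\chi\bigl((b_{d}-\rho)/c_{1}\bigr)\bigl(\fg[\hat W,\hat P]-g^{*}\bigr)\ \text{ on }O,
\qquad\hat g=g^{*}\ \text{ elsewhere.}
\]
The correction term vanishes unless $t\le\rho\le2t$ and $\rho\ge b_{d}-2c_{1}$, so $\hat g$ is smooth. It is obtained from tame
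and uniformly analytic families by operations which preserve tameness, and $\hat g-g_{d}\to0$ uniformly.

The function $\hat W$ lies between $W_{d}$ and $W_{d'}$, is increasing in $\rho$ when $\sup|d-d'|$ is small, and is negative
where $\rho\le b_{d}-c_{1}$. Hence $\hat g=\fg[\hat W,\hat P]$ near the hypersurface $\{r^{2}=\hat W\}$, which is therefore
minimal. This hypersurface joins $SG(u_{d})$ to $SG(u_{d'})$, and the result is the symmetric graph of a function $\hat u$
between $u_{d}$ and $u_{d'}$. On $\{t\le\hat u\le2t\}$ we have $\hat u-u_{d}\to0$ uniformly in $C^{2}$, so $\hat u$ is
$\delta_{0}$-admissible when $\sup|d-d'|$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume $\tau<\frac12$ and $2m_{2}^{2}\tau\le\delta_{0}$. Let $U_{1},U_{2},\ldots$ list the open balls in $\R^{\ell}$ with
rational center and radius, each ball occurring infinitely often. Put $t_{j}=4^{-j}\tau$ and $\rho_{j}=t_{j}/100$. For
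$I\subset\{1,2,\ldots\}$ let
\[
p_{I}=\sum_{j\in I}t_{j}e_{1}\in\R^{4},\qquad
d_{I}(y)=\sup_{j\in I}\,\min\{\epsilon_{j},\dist(y,\R^{\ell}\setminus U_{j})\},\qquad d_{\emptyset}=0,
\]
where the numbers $\epsilon_{j}\in(0,1)$ are chosen next.

\emph{The metric.} Let $I$ be finite and nonempty, $j=\max I$ and $I'=I\setminus\{j\}$. Then $|d_{I}-d_{I'}|\le\epsilon_{j}$.
Let $\hat u_{I},\hat g_{I}$ be given by Lemma~\ref{transition} with $t=\rho_{j}$, $d=d_{I'}$, $d'=d_{I}$, and put
\[
\gamma_{I}=\chi_{I}(x)\,(\hat g_{I}-g_{d_{I'}}),\qquad\chi_{I}(x)=\chi\bigl(5|x-p_{I}|/t_{j}-1\bigr).
\]
Here $\chi_{I}=1$ for $|x-p_{I}|\le\frac25t_{j}$, $\chi_{I}=0$ for $|x-p_{I}|\ge\frac35t_{j}$, and $\gamma_{I}=0$ for
$\rho\ge2\rho_{j}$. By the lemma and~\eqref{tame-conv} we can fix $\epsilon_{j}$ so small that the lemma applies and
$\|\gamma_{I}\|\le t_{j}$ for all $2^{j-1}$ sets $I$ with $\max I=j$. Define
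\[
g=g_{0}+\sum_{I}\gamma_{I}.
\]
Then $\|g-g_{0}\|\le\tau/2$, and $g=g_{0}$ outside $\{r<\tau,\ \rho<\tau\}$.

\emph{The hypersurface.} Given $K$ and $\epsilon$, choose $j_{0}$ with $2t_{j_{0}}<\epsilon$ and let
\[
J=\{j\ge j_{0}:U_{j}\cap K=\emptyset\},\qquad J_{j}=J\cap[1,j],\qquad d_{j}=d_{J_{j}},\qquad p=p_{J}.
\]
Then $|p|<\epsilon$ and $\bigcup_{j\in J}U_{j}=\R^{\ell}\setminus K$. Let $(u^{j},g^{j})=(\hat u_{J_{j}},\hat g_{J_{j}})$ if
$j\in J$, and $(u^{j},g^{j})=(u_{d_{j}},g_{d_{j}})$ if $j\notin J$. In either case $(SG(u^{j}),g^{j})$ is the pair belonging to
$d_{j-1}$ in $\{\rho\ge2\rho_{j}\}$, and the pair belonging to $d_{j}$ in $\{\rho\le\rho_{j}\}$. So there are a hypersurface
$M_{J}$ and a metric $g_{J}$ on $\{\rho>0\}$ with
\[
(M_{J},g_{J})=(SG(u^{j}),g^{j})\ \text{ in }\{2\rho_{j+1}<\rho<\rho_{j-1}\},\qquad j\ge1\quad(\rho_{0}=\infty).
\]
The hypersurface $M_{J}$ is minimal for $g_{J}$, and by telescoping
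\begin{equation}\label{telescope}
g_{J}=g_{0}+\sum_{j\in J}(\hat g_{J_{j}}-g_{d_{j-1}}).
\end{equation}
Each $u^{j}$ is strictly increasing in $r$ and satisfies $u^{j}\ge\frac12r$. Hence $M_{J}=SG(u)$ for a $\delta_{0}$-admissible
function $u$, which near each point of $\{u>0\}$ agrees with one of the $u^{j}$. We take $M=M_{J}+(p,0,0)$. Then (iii) holds.

Since $d_{j}(y)\le\dist(y,K)$, \ref{ex}\,(ii) gives $|u-r|\le C(r+\dist(y,K))^{2}$. Thus each point of
$\{p\}\times\{0\}\times K$ is a singular point with tangent cone $\Cyl$. If $y_{0}\notin K$, then near $y_{0}$ the functions
$d_{j}$ have a positive lower bound independent of $j$, for $j$ large. By \ref{ex}\,(ii) the same is true of the $u^{j}$, so
$(p,0,y_{0})\notin\overline M$. This proves (ii).

\emph{$M$ is minimal for $g$.} Since $g_{J}$ does not depend on $x$, the translate $M$ is minimal for $g_{J}$. We claim that
$g=g_{J}$ near each point $(x,\xi,y)\in M$. Only indices $j$ with $\rho\le2\rho_{j}$ contribute to either sum near this point,
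and there are finitely many of them. For such $j$ we have $|x-p|\le2\rho\le\frac1{25}t_{j}$ and
$|p-p_{J_{j}}|\le\frac13t_{j}$, so $|x-p_{J_{j}}|<\frac25t_{j}$. Every other $I\subset\{1,\ldots,j\}$ has
$|p_{I}-p_{J_{j}}|\ge t_{j}$, and hence $|x-p_{I}|>\frac35t_{j}$. So, among the sets $I$ with $\max I=j$, we have $\chi_{I}=1$
near $x$ if $I=J_{j}$, and $\chi_{I}=0$ near $x$ otherwise. The claim follows from~\eqref{telescope}.

Theorem~\ref{crit}, applied after translation by $-p$, now gives (i).
\end{proof}

\section{Radial Solutions of the SME}\label{radial}

Let $\varphi(r)$ be the solution of $\cM(\varphi)=0$, that is of
\[
\varphi''=3\bigl(1+(\varphi')^{2}\bigr)\bigl(1/\varphi-\varphi'/r\bigr),
\]
with $\varphi(0)=1$ and $\varphi'(0)=0$. Its symmetric graph is a leaf of the foliation of \cite{BDG69,HS85}. We use the
following facts from \cite[\S4]{Sim23}: $\varphi(|x|)$ is smooth on $\R^{4}$, and for $r>0$
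\begin{equation}\label{phi}
\varphi''>0,\qquad0<\varphi'<1,\qquad\varphi-r\approx(1+r)^{-2},\qquad\varphi-r\varphi'\approx(1+r)^{-2}.
\end{equation}
Since $r$ also solves the SME, interior estimates give $|D^{i}(\varphi-r)|\le C_{i}r^{-2-i}$ for $r\ge1$. For $\lambda>0$ let
$\varphi_{\lambda}(r)=\lambda\varphi(r/\lambda)$, and let $\cL_{\lambda}$ be the linearization of $\cM$ at $\varphi_{\lambda}$,
acting on functions of $x$ alone.

\begin{lemma}\label{radial-lem}
We have $(Du,uD^{2}u)\in\cJ$ for $u=\varphi_{\lambda}(|x|)$, and for $u=|x|$ at points $x\ne0$. Moreover, for some $c>0$,
\[
\cL_{\lambda}(\varphi_{\lambda}-r\varphi_{\lambda}')=0,\qquad
\cL_{\lambda}\varphi_{\lambda}^{-5/2}\le-c\,\varphi_{\lambda}^{-9/2},\qquad
\cL_{\lambda}\varphi_{\lambda}^{-1/2}\ge c\,\varphi_{\lambda}^{-5/2}.
\]
\end{lemma}

\begin{proof}
The function $|x|$ corresponds to $\alpha=\beta=1$ in~\eqref{J}. For the rest we may take $\lambda=1$. Put
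$\alpha=(\varphi')^{2}$ and $\beta=\varphi\varphi'/r$. The equation says that $\varphi\varphi''=3(1+\alpha)(1-\beta)$. So
$\beta<1$, and for the first claim it remains to show that $3\beta>2+\alpha$. (A slightly sharper inequality is
in~\cite{Liu26}.) This holds at $r=0$, where $\alpha=0$ and $\beta=\frac34$. Also
\[
r\alpha'=6\alpha(1+\alpha)(1-\beta)/\beta,\qquad r\beta'=\alpha-\beta+3(1+\alpha)(1-\beta).
\]
At a first point where $3\beta=2+\alpha$ these would give $r(3\beta-\alpha)'=(1-\alpha)^{2}(2+3\alpha)/(2+\alpha)>0$, which is
impossible.

The function $\varphi_{\lambda}-r\varphi_{\lambda}'$ equals $\lambda\partial_{\lambda}\varphi_{\lambda}$, so it is annihilated by
$\cL_{\lambda}$. From
\[
\cL_{1}\psi=\frac{\psi''}{1+\alpha}-\frac{2\varphi'\varphi''\psi'}{(1+\alpha)^{2}}+\frac{3\psi'}r+\frac{3\psi}{\varphi^{2}}
\]
we compute
\[
(1+\alpha)\,\varphi^{k+2}\cL_{1}\varphi^{-k}=3(1-k)+\alpha\bigl((k+1)(k+3)-6k\beta\bigr).
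\]
For $k=\frac12$ the right side is at least $\frac32$. For $k=\frac52$ it is at most
$-\frac92+\frac{37}4\alpha-5\alpha^{2}\le-\frac15$.
\end{proof}

\section{Weights and Supersolutions}\label{weights}

Fix $d\in\cD$. Let $K=d^{-1}(0)$ and $\Omega=\R^{4+\ell}\setminus(\{0\}\times K)$, and write $z=(x,y)$. The construction
depends on a small parameter $\sigma_{0}>0$. In this section and in \S\ref{approx} and \S\ref{existence}, $o(1)$ denotes a
quantity which tends to $0$ with $\sigma_{0}$, uniformly in $d$ and $z$. Constants are independent of $d$, and are independent
of $\sigma_{0}$ until that parameter is fixed in \S\ref{existence}.

On $\Omega$ define
\[
\sigma(z)=\Bigl(\frac{1+r^{2}}{\sigma_{0}}+\int_{\R^{\ell}}\bigl(r^{2}+|y-y'|^{2}+d(y')^{2}\bigr)^{-(\ell+1)/2}dy'\Bigr)^{-1}.
\]
Since $d$ is Lipschitz, $r^{2}+|y-y'|^{2}+d(y')^{2}\approx(r+d(y))^{2}+|y-y'|^{2}$. Therefore
\begin{equation}\label{sigma}
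\sigma\approx\min\{r+d(y),\ \sigma_{0}/(1+r^{2})\}.
\end{equation}
Replace $z$ by $z+w$ with $w$ complex and $|w|\le c\sigma(z)$, extending the squares as polynomials. This multiplies $1+r^{2}$
and the integrand by factors $1+O(|w|/\sigma)$. So $\sigma$ extends holomorphically, with $\sigma(z+w)=\sigma(z)+O(|w|)$.

Let $\Lambda(s)=\int_{s}^{\infty}\omega$, which is finite because of~\eqref{DC}. Define symmetric functions $L,R,h,\eta$ on
$\Omega$ by
\[
\Lambda(\log L)=\sigma,\qquad R=\omega(\log L),\qquad h=R/L,\qquad\eta=e^{-L}.
\]
Here $\eta$ will be the size of the leaf, $h$ the length over which $\eta$ changes by a bounded factor, and $R$ the radius of
analyticity of the metric. We have $L\to\infty$ as $\sigma\to0$. From $|\omega'|\le\omega$ we get $\Lambda\ge\omega$, and
$\omega(s)\ge ce^{-s}$ for $s\ge0$. Hence
\begin{equation}\label{poly}
1/L=o(1),\qquad\sigma\ge R\ge c/L,\qquad r^{2}\le CL,\qquad1/h\le CL^{2}.
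\end{equation}
In particular, a positive power of $\eta$ multiplied by any powers of $1/h$ and $1+r$ is $o(1)$.

By~\eqref{omega}, $\Lambda(s+w)=\Lambda(s)-\omega(s)(w+O(|w|^{2}))$. So $\Lambda^{-1}$ is holomorphic on the disc of radius
$c\omega(s)$ about $\Lambda(s)$, with derivative $O(1/\omega(s))$. It follows that $L,R,h,\eta$ extend holomorphically to the
ball $|w|\le cR(z)$ about each $z\in\Omega$, and that on this ball
\begin{equation}\label{slow}
\frac{L(z+w)}{L(z)},\ \frac{R(z+w)}{R(z)},\ \frac{h(z+w)}{h(z)}=1+O\Bigl(\frac{|w|}{R(z)}\Bigr),\qquad
\frac{\eta(z+w)}{\eta(z)}=\exp O\Bigl(\frac{|w|}{h(z)}\Bigr).
\end{equation}
In particular $|Dh|=o(1)$ and $|D^{j}\eta|\le C_{j}\eta h^{-j}$. We extend $h$ and $\eta$ continuously by $0$ to
$\{0\}\times K$.

Put
\[
S=\min\{r+\eta,\ h\},\qquad\vartheta=(S/h)^{3/2}+(\eta/S)^{1/2},
\]
so that $\eta\le S\le h$. Let $|\psi|_{j;z}$ be the $C^{j,1/2}$ norm of $w\mapsto\psi(z+S(z)w)$ on the open ball
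$|w|<\frac14$; on this ball all the weights are comparable to their values at $z$. Let $X$ and $Y$ be the Banach spaces of
symmetric functions on $\Omega$ with norms
\[
\|\psi\|_{X}=\sup_{z}\frac{|\psi|_{2;z}}{\eta^{3}S^{-2}},\qquad\|F\|_{Y}=\sup_{z}\frac{|F|_{0;z}}{\eta^{3}S^{-4}\vartheta}.
\]

Let $\lambda(y)=\eta(0,y)$ and $h_{0}(y)=h(0,y)$. Let $\chi_{0}=\chi(r/h_{0}(y))$ for $y\notin K$, and $\chi_{0}=0$ for $y\in K$.
Our approximate solution is
\[
\bar u=r+\chi_{0}\,(\varphi_{\lambda(y)}(r)-r),
\]
which is smooth on $\Omega$. Where $r\ge h_{0}$ we have $h\le2r$, $S\approx h$ and $\vartheta\approx1$. Where $r\le2h_{0}$ we
have $h\approx h_{0}$, $\eta\approx\lambda$ and $S\approx\varphi_{\lambda}\approx r+\lambda$, and the estimates of
\S\ref{radial} give
\begin{equation}\label{y-der}
|D_{x}^{i}\varphi_{\lambda(y)}|\le C_iS^{1-i},\qquad
|D_{x}^{i}D_{y}^{j}\varphi_{\lambda(y)}|\le C_{ij}\lambda^{3}S^{-2-i}h^{-j}\quad(j\ge1).
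\end{equation}
In particular $\bar u\approx r+\eta$ on $\Omega$. Let $\cL$ be the linearization of $\cM$ at $\bar u$.

\begin{lemma}\label{linear}
If $\sigma_{0}$ is small, then $\|h^{2}\cM(\bar u)\|_{X}\le C$. Moreover there is a constant $\Gamma>0$ such that, for each
$F\in Y$, the equation
\[
(\cL-\Gamma h^{-2})\psi=F
\]
has a unique solution $\psi\in X$, and $\|\psi\|_{X}\le C\|F\|_{Y}$.
\end{lemma}

\begin{proof}
The operators $\cM$ and $\cL$ differ from the operators obtained by discarding all $y$-derivatives by a sum of terms, each of
which contains at least two $y$-derivatives. Where $r\le h_{0}$ we have $\bar u=\varphi_{\lambda(y)}$, so~\eqref{y-der} gives
$|\cM(\bar u)|\le C\eta^{3}S^{-2}h^{-2}$, and each further derivative costs at most $C/S$. Where $h_{0}\le r\le2h_{0}$ we have
$|D^{j}(\bar u-r)|\le C_j\eta^{3}h^{-2-j}$, which gives the same bounds. Elsewhere $\cM(\bar u)=0$. This proves the first claim.

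Next let
\[
\Psi=\chi_{0}\Bigl(\varphi_{\lambda}-r\varphi_{\lambda}'+\lambda^{7/2}\varphi_{\lambda}^{-5/2}
-c_{2}\lambda^{3}h_{0}^{-3/2}\varphi_{\lambda}^{-1/2}\Bigr)+(1-\chi_{0})\,\eta^{3}h^{-2}.
\]
If the constant $c_{2}>0$ is small, then $\Psi\approx\eta^{3}S^{-2}$ by~\eqref{phi}. Also
$|D_{x}^{i}D_{y}^{j}\Psi|\le C\Psi S^{-i}h^{-j}$ for $i+j\le2$. Where $r\le h_{0}$, the remark about $y$-derivatives shows that
$\cL\Psi=\cL_{\lambda}\Psi+O(\Psi/h^{2})$, and by Lemma~\ref{radial-lem}
\[
\cL_{\lambda}\Psi\le-c\bigl(\lambda^{7/2}S^{-9/2}+\lambda^{3}h^{-3/2}S^{-5/2}\bigr)\le-c'\eta^{3}S^{-4}\vartheta.
\]
Where $r\ge h_{0}$, both $|\cL\Psi|$ and $\eta^{3}S^{-4}\vartheta$ are at most $C\Psi/h^{2}$. So for large $\Gamma$
\begin{equation}\label{super}
(\cL-\tfrac12\Gamma h^{-2})\Psi\le-c\,\eta^{3}S^{-4}\vartheta\quad\text{on }\Omega.
\end{equation}

Because it has the positive strict supersolution $\Psi$, the operator $\cL-\Gamma h^{-2}$ satisfies the maximum principle on
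every smooth symmetric domain with compact closure in $\Omega$. So the Dirichlet problem with zero boundary values has a unique
solution there \cite[Chapter 6]{GT83}. This solution is symmetric, and by~\eqref{super} it is bounded by $C\|F\|_{Y}\Psi$. After
rescaling by $S(z)$ the operator is uniformly elliptic, with coefficients bounded in $C^{1}$. Exhausting $\Omega$ and using the
interior Schauder estimates, we obtain a solution with $\|\psi\|_{X}\le C\|F\|_{Y}$.

For uniqueness let $Z=L+(1+|y|^{2})^{1/2}$, which tends to $\infty$ at $\{0\}\times K$ and at infinity. We have
$|D^{j}Z|\le CZh^{-j}$ for $j\le2$, and $|D_{x}Z|\le CZrh^{-2}$ since $Z$ is even in $x$. The coefficients of $D_{x}$, $D_{y}$
and $D_{x}D_{y}$ in $\cL$ are $O(1/S)$, $O(1/h)$ and $O(S/h)$ respectively. Hence $\cL(Z\Psi)=Z\cL\Psi+O(Z\Psi/h^{2})$, and
$(\cL-\Gamma h^{-2})(Z\Psi)<0$ if $\Gamma$ is large. If $\psi\in X$ solves the homogeneous equation, then $\psi/(Z\Psi)\to0$ at
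$\{0\}\times K$ and at infinity, so $\psi=0$ by the maximum principle.
\end{proof}

\section{Approximation by Analytic Functions}\label{approx}

By~\eqref{on-cone}, the leading effect of the function $f$ on the equation is to add the term $3f/\bar u$. We now show that a
term of this form can nearly cancel any $F$ with $h^{2}F\in X$. The point is that $f$ is analytic on the scale $R$, although $F$
is only controlled on the much smaller scale $h=R/L$.

\begin{lemma}\label{approx-lem}
Let $\mu\in(0,\frac14)$, and let $\sigma_{0}$ be small, depending on $\mu$. There is a linear operator $\cS$, defined on
$\{F:h^{2}F\in X\}$, such that if $\|h^{2}F\|_{X}\le1$ then $f=\cS F$ is symmetric and:
\begin{itemize}
\item[\rm(i)] $\|F+3f/\bar u\|_{Y}\le C\mu^{1/2}$, with $C$ independent of $\mu$;
\item[\rm(ii)] $|D^{i}f|\le C_{\mu}\,\eta^{3}h^{-4-i}(r+h)$ for $i\le3$;
\item[\rm(iii)] for each $z\in\Omega$, $f$ extends holomorphically to the ball of radius $c_{\mu}R(z)$ about $z$, and
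$|f|\le C_{\mu}\eta(z)$ there.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\chi_{\mu}=\chi(r/(\mu h))$. On its support $S\le3\mu h$. Since $|F|_{2;z}\le C\eta^{3}S^{-4}(S/h)^{2}$ and
$\vartheta\ge(S/h)^{3/2}$, we have $\|\chi_{\mu}F\|_{Y}\le C\mu^{1/2}$. On the support of $1-\chi_{\mu}$ we have $S\ge\mu h$.
Hence
\[
G=(1-\chi_{\mu})\,\bar u\,h^{4}\eta^{-3}F\qquad\text{satisfies}\qquad|G|+h|DG|\le C_{\mu}(r+h).
\]

Fix a real radial Schwartz function $\theta$ on $\R^{4+\ell}$ with $\int\theta=1$ whose Fourier transform is supported in the
unit ball. It extends to an entire function with $|\theta(t)|\le Ce^{|\operatorname{Im}t|}$. For $\epsilon\in(0,1)$, to be
chosen, define
\begin{equation}\label{kernel}
\begin{gathered}
\cK G(z)=\int k(z,z')\,G(z')\,dz',\qquad f=\cS F=-\tfrac13\eta^{3}h^{-4}\,\cK G,\\
k(z,z')=(\epsilon h(z))^{-4-\ell}\,\theta\Bigl(\frac{z-z'}{\epsilon h(z)}\Bigr)
\exp\Bigl(-\frac{(z-z')\cdot(z-z')}{h(z)R(z)}\Bigr).
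\end{gathered}
\end{equation}
For real $z$ put $t=(z-z')/(\epsilon h(z))$. The last factor in $k$ is $\exp(-\epsilon^{2}|t|^{2}/L(z))$. So
by~\eqref{slow}, with constants independent of $\epsilon$,
\[
|D_{z}^{i}k|\le C(\epsilon h)^{-4-\ell-i}(1+|t|)^{-6-\ell}\quad(i\le3),\qquad|\cK1-1|\le C\epsilon^{2},\qquad|D\cK1|\le C/h.
\]
Furthermore
\[
|G(z')-G(z)|\le C_{\mu}\,\epsilon|t|\,(r+h)(z)\quad\text{for all }z'\in\Omega.
\]
For $\epsilon|t|\le1$ this follows from the bound on $DG$. For $\epsilon|t|>1$ it follows from the bound on $G$, because $r+h$
has Lipschitz constant at most $2$. Writing $G(z')=G(z)+(G(z')-G(z))$ in the integrals for $\cK G$ and its derivatives, we get
\[
|\cK G-G|\le C_{\mu}\epsilon\,(r+h),\qquad h|D\cK G|\le C_{\mu}(r+h),\qquad
|D^{i}\cK G|\le C_{\mu}(\epsilon h)^{-i}(r+h)\quad(i\le3).
\]
By interpolation, $|\cK G-G|_{0;z}\le C_{\mu}\epsilon^{1/2}(r+h)$. Now
\[
F+3f/\bar u=\chi_{\mu}F+\eta^{3}h^{-4}(G-\cK G)/\bar u,
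\]
and $(r+h)/\bar u\le Ch/S$. So the last term has $|\cdot|_{0;z}$ norm at most
$C_{\mu}\epsilon^{1/2}\eta^{3}S^{-4}(S/h)^{3}$. We fix $\epsilon=\epsilon(\mu)$ with $C_{\mu}\epsilon^{1/2}\le\mu^{1/2}$. This
proves (i) and (ii).

For (iii) let $w$ be complex with $|w|\le c_{\mu}R(z)$, and put $s=|z-z'|/R(z)$, $L=L(z)$. By~\eqref{slow}, the argument of
$\theta$ in $k(z+w,z')$ has imaginary part at most $Cc_{\mu}L(1+s)/\epsilon$. The quotient in the exponential has real part at
least $L(s^{2}-Cc_{\mu}(1+s)^{2})$. If $c_{\mu}/\epsilon$ is small enough, it follows that
\[
|k(z+w,z')|\le C(\epsilon h(z))^{-4-\ell}e^{L/2-Ls^{2}/4},\qquad|\eta(z+w)|^{3}\le e^{-2L}.
\]
So~\eqref{kernel} defines a holomorphic function of $w$, and $|f(z+w)|\le C_{\mu}h^{-8-\ell}(1+r)e^{-3L/2}$. By~\eqref{poly}
this is at most $C_{\mu}e^{-L}$.
\end{proof}

\section{Minimality and Strict Stability}\label{minimizing}

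Here we prove Theorem~\ref{crit}. As in \cite{DP09,Liu26}, we show that the level sets of a suitable function have mean
curvature of the correct sign on each side of $M=SG(u)$.

\begin{proof}[Proof of Theorem \ref{crit}]
On $\{u>0,\ \rho>0\}$ let
\[
\Theta=\tfrac27\bigl(\rho^{7/2}-u^{7/2}\bigr),\qquad\nu=\frac{\nabla\Theta}{|\nabla\Theta|},\qquad
\cN=u^{-3/2}|\nabla\Theta|\dv\nu=u^{-3/2}\bigl(\Delta\Theta-\nabla^{2}\Theta(\nu,\nu)\bigr),
\]
all taken with respect to $g$. Put $s=\rho/u$, $q=Du$ and $B=uD^{2}u$. We fix $x$, $y$ and $e_{\rho}=\xi/\rho$, and regard $\cN$
as a function of $s$. Since $M$ is minimal, $\cN(1)=0$. We claim that for small $\delta_{0}$
\begin{equation}\label{sign}
\cN(s)\text{ has the sign of }s-1,\qquad\text{and}\qquad\cN'(1)\ge c>0.
\end{equation}

The Euclidean gradient of $\Theta$ has components $-u^{5/2}q$ and $\rho^{5/2}e_{\rho}$. Its Euclidean Hessian is block diagonal,
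with blocks $-u^{3/2}(B+\frac52q\otimes q)$ and $\rho^{3/2}(I+\frac32e_{\rho}\otimes e_{\rho})$. So the Euclidean counterpart of
$\cN$ is
\[
\cN_{0}(s)=3s^{3/2}-\tr B+\frac{B(q,q)+\frac52|q|^{2}(s^{3/2}-s^{5})}{|q|^{2}+s^{5}}.
\]
Changing the metric from $g_0$ to $g$ changes $u^{3/2}\cN_{0}$ by $O(|g-g_{0}||D^{2}\Theta|+|Dg||D\Theta|)$, and $u+\rho\le3$
wherever $g\ne g_{0}$. Differentiation in $s$ does not fall on $u$. Therefore
\begin{equation}\label{N-err}
|\cN-\cN_{0}|\le C\delta_{0}(1+s)^{3/2}\ \text{ for all }s,\qquad|\cN'-\cN_{0}'|\le C\delta_{0}\ \text{ for }\tfrac12\le s\le2.
\end{equation}

Suppose first that $(q,B)\in\cJ$. Then $\tr B=3+3\alpha(1-\beta)$ and $B(q,q)=3\alpha(1+\alpha)(1-\beta)$. Substitution gives
\[
(1+\alpha s^{-5})\,\cN_{0}(s)=T(s):=3(s^{3/2}-1)+\tfrac{11}2\alpha(s^{-7/2}-1)+3\alpha\beta(1-s^{-5}).
\]
We have $T(1)=0$, and $T'>0$ if $\alpha=0$. If $\alpha>0$, the arithmetic--geometric mean inequality with weights
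$\frac3{13},\frac{10}{13}$ gives
\[
s^{-1/2}T'(s)=\tfrac92+15\alpha\beta s^{-13/2}-\tfrac{77}4\alpha s^{-5}
\ge\tfrac14\alpha s^{-5}\bigl(78\,(\beta^{10}/\alpha^{3})^{1/13}-77\bigr).
\]
The function $((2+\alpha)/3)^{10}/\alpha^{3}$ has its minimum at $\alpha=\frac67$, so
\[
\beta^{10}/\alpha^{3}\ge(\tfrac{20}{21})^{10}(\tfrac76)^{3}>0.97>(\tfrac{77}{78})^{13}.
\]
Thus $T'>0$ in all cases. Hence $\cN_{0}$ has the sign of $s-1$, and $\cN_{0}'(1)>0$.

Now let $(q,B)$ be within distance $\delta_{0}$ of $\cJ$. The trace of $B$ exceeds its largest eigenvalue by at least
$\frac43-C\delta_{0}$. So there is a fixed $s_{0}\in(0,\frac12)$ such that $\cN_{0}\le-1$ for $s\le s_{0}$ and
$\cN_{0}\ge s^{3/2}$ for $s\ge1/s_{0}$. For $s\in[s_{0},1/s_{0}]$, $\cN_{0}$ is a smooth function of $(s,q,B)$. By the
compactness of $\cJ$ and~\eqref{N-err}, if $\delta_{0}$ is small then $\cN'\ge c$ on a fixed neighborhood of $s=1$, and $\cN$
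has the sign of $s-1$ outside this neighborhood. Since $\cN(1)=0$, this proves~\eqref{sign}.

Let $E=\{\rho<u\}$, and let $E'$ be a set of locally finite perimeter such that $E\triangle E'$ has compact closure in an open
ball $U$. The field $\nu$ is smooth off $\{x=0\}\cup\{\xi=0\}$. This set has codimension $4$, so there are cutoff functions
$0\le\zeta_{i}\le1$ which vanish near it, increase to $1$ on its complement, and satisfy $\int_{U}|\nabla\zeta_{i}|\to0$.
By~\eqref{sign} and the divergence theorem,
\[
0\le\int(1_{E'}-1_{E})\,\zeta_{i}\dv\nu\le\operatorname{Per}_{g}(E';U)-\int_{M\cap U}\zeta_{i}+\int_{U}|\nabla\zeta_{i}|.
\]
In the limit, $\operatorname{Per}_{g}(E;U)\le\operatorname{Per}_{g}(E';U)$.

Finally, the level sets of $\Theta$ give a variation of $M$ with normal speed $\psi=1/|\nabla\Theta|$. Their mean curvature is
$\dv\nu=\psi u^{3/2}\cN$, and $\partial_{s}\Theta=u^{7/2}$ at $s=1$. So the formula for the variation of mean curvature
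and~\eqref{sign} give
\[
-\Delta_{M}\psi-\bigl(|A_{M}|^{2}+\Ric(\nu,\nu)\bigr)\psi=\cN'(1)\,\rho^{-2}\psi\ge c\rho^{-2}\psi\quad\text{on }M.
\]
Multiplying by $\zeta^{2}/\psi$ and integrating by parts, we see that for $\zeta\in C^{1}_{c}(M)$ the right side
of~\eqref{stab} is at least $c\int_{M}\rho^{-2}\zeta^{2}$. Since $|A_{M}|^{2}+|\Ric|\le C\rho^{-2}$, it is also at least
$\int_{M}(|\nabla_{M}\zeta|^{2}-C\rho^{-2}\zeta^{2})$. A convex combination of these bounds gives~\eqref{stab}. The inequality
extends to all $\zeta\in C^{\infty}_{c}(\R^{8+\ell})$ by a cutoff in $\rho$, because $M\cap\{\rho<t\}$ has locally area
$O(t^{7})$.
\end{proof}

\section{Proof of Theorem \ref{ex}}\label{existence}

We look for $u=\bar u+\psi$ with $\|\psi\|_{X}\le c_{0}$, where $c_{0}$ is a small constant, and we let $f$ depend on $\psi$
through
\[
F=\cM(\bar u)+\Gamma h^{-2}\psi,\qquad f=\cS F.
\]
By Lemma~\ref{linear}, $\|h^{2}F\|_{X}\le C$. Put
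\[
\cQ(\psi)=\cM(u)-\cM(\bar u)-\cL\psi,\qquad\cE(\psi)=\cM(u,f)-\cM(u)-3f(x,y)/\bar u.
\]
The equation $\cM(u,f)=0$ is then equivalent to
\begin{equation}\label{fixed}
(\cL-\Gamma h^{-2})\psi=-(F+3f/\bar u)-\cQ(\psi)-\cE(\psi).
\end{equation}

We estimate the three terms on the right, as maps from the ball $\|\psi\|_{X}\le c_{0}$ to $Y$. By
Lemma~\ref{approx-lem}\,(i), the first has norm and Lipschitz constant at most $C\mu^{1/2}$.

For the second, note that $S\cM(u)$ is a smooth function of the bounded quantities
\begin{equation}\label{jet}
S/u,\qquad Du,\qquad SD^{2}u,
\end{equation}
where we freeze $S=S(z)$. Adding $\psi$ changes these by $O((\eta/S)^{3}\|\psi\|_{X})$. Since
$S^{-1}(\eta/S)^{6}\le\eta^{3}S^{-4}\vartheta$, we get
\[
\|\cQ(\psi)-\cQ(\psi')\|_{Y}\le C(\|\psi\|_{X}+\|\psi'\|_{X})\,\|\psi-\psi'\|_{X},\qquad\cQ(0)=0.
\]

For the third, let $N=\eta^{3}h^{-4}(r+h)$. We have $|u-r|\le C\eta^{3}S^{-2}=o(1)h$, so Lemma~\ref{approx-lem}\,(ii) gives
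$h^{i}|D^{i}f|\le C_{\mu}N$ for $i\le3$, both at $(r,y)$ and at $(u,y)$. By~\eqref{Muf}, $S(\cM(u,f)-\cM(u))$ is a smooth
function of the quantities~\eqref{jet} and of $(f,SDf)$ evaluated at $(u,y)$, and it vanishes when the latter vanish. We claim
that
\begin{equation}\label{E-est}
|\cE(\psi)|_{0;z}\le C_{\mu}\,S^{-1}N\bigl(N+(\eta/S)^{3}\bigr).
\end{equation}
If $r\le\eta$ then $S\approx\eta$, and this is immediate. If $r>\eta$, the quantities~\eqref{jet} for $u$ and for $\bar u$ differ
from those of the function $r$ by $O((\eta/S)^{3})$, and the values of $(f,SDf)$ at $(u,y)$ and at $(r,y)$ differ by at most
$C_{\mu}N(\eta/S)^{3}$. These bounds hold in the norm $|\cdot|_{0;z}$, so~\eqref{E-est} follows from~\eqref{on-cone}. Since $f$
is an affine function of $\psi$ and is controlled in $C^{3}$, the same argument bounds $|\cE(\psi)-\cE(\psi')|_{0;z}$ by the
right side of~\eqref{E-est} times $\|\psi-\psi'\|_{X}$. That right side, divided by $\eta^{3}S^{-4}(\eta/S)^{1/2}$, is at most
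$C_{\mu}(N^{2}\eta^{-7/2}+N\eta^{-1/2})$. By~\eqref{poly}, $\cE$ therefore has norm and Lipschitz constant $o(1)$ for each fixed
$\mu$.

We now fix $c_{0}$, then $\mu$, then $\sigma_{0}$, each sufficiently small. By Lemma~\ref{linear} and the contraction mapping
principle, \eqref{fixed} has a unique solution with $\|\psi\|_{X}\le c_{0}$, and this solution satisfies
$\|\psi\|_{X}\le C\mu^{1/2}$. Let $u_{d}=\bar u+\psi$ and $f_{d}=f$, both extended by $0$ to $\{0\}\times K$. By elliptic
regularity $u_{d}$ is smooth on $\Omega$. If $d\equiv0$ then $\bar u=r$, so $\psi=0$ and $f=0$. It remains to verify (i)--(iv).

\smallskip
\emph{Proof of {\rm(i)}.} Minimality is the equation $\cM(u_{d},f_{d})=0$. Where $r\le h_{0}$, by~\eqref{y-der} the pair
$(Du_{d},u_{d}D^{2}u_{d})$ differs by at most $C\mu^{1/2}+C\eta/h$ from the corresponding pair for $\varphi_{\lambda}(|x|)$ with
$\lambda$ frozen. Where $r\ge h_{0}$, it differs by at most $C(1+r)\eta^{3}h^{-4}$ from the pair for $|x|$. In the two regions we
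have, respectively, $u_{d}=(1+O(\mu^{1/2}))\varphi_{\lambda}$ and $u_{d}=(1+o(1))r$. Also $|u_{d}-r|\le C\eta$ everywhere. By
Lemma~\ref{radial-lem} and~\eqref{poly}, $u_{d}$ is $\delta$-admissible if $\mu$ and $\sigma_{0}$ were chosen small enough.

\smallskip
\emph{Proof of {\rm(ii)}.} By \eqref{poly} and~\eqref{sigma}, $\eta\le CL^{-2}\le C\sigma^{2}\le C(r+d(y))^{2}$. Also
$u_{d}(0,y)\ge\frac12\eta(0,y)$, where $\eta$ is a positive increasing function of $\sigma$ and
$\sigma(0,y)\approx\min\{d(y),\sigma_{0}\}$.

\smallskip
\emph{Proof of {\rm(iii)}.} Lemma~\ref{approx-lem}\,(iii) and the Cauchy estimates give
\[
|D^{k}f_{d}|\le C^{k+1}k!\,\omega(\log L)^{-k}e^{-L}\quad\text{on }\Omega.
\]
By~\eqref{poly}, each derivative is $O(\sigma^{2})$, so $f_{d}$ is smooth on $\R^{4+\ell}$ and vanishes to infinite order on
$\{0\}\times K$. Let $k\ge1$. If $L\le k$ then $\omega(\log L)^{-1}\le n_{k}$. If $L>k$ then
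$\omega(\log L)^{-1}\le n_{k}L/k$ by~\eqref{omega}, and $(L/k)^{k}e^{-L}\le1$. In both cases
$|D^{k}f_{d}|\le C^{k+1}k!\,n_{k}^{k}$, so $\{f_{d}\}$ is tame.

On $\{t\le\rho\le1/t\}$ the radius $R$ is bounded below, so the $f_{d}$ are uniformly analytic there. Since
$u_{d}\approx r+\eta$, the functions $\sigma$ and $S$ are bounded below on $\{t\le u_{d}\le1/t\}$. Thus, on balls of a fixed
radius about the points of this set, the $u_{d}$ are bounded in $C^{2,1/2}$ and solve uniformly elliptic equations~\eqref{Muf}
with uniformly analytic coefficients. Such solutions extend holomorphically, with radius and bound depending only on these data,
by the interior analyticity theorem \cite{Mor58,Fri58}.

\smallskip
\emph{Proof of {\rm(iv)}.} Suppose first that $d_{i}\to d$ locally uniformly. Then the functions $\sigma,L,R,h,\eta,\bar u$
belonging to $d_{i}$ converge smoothly, on compact subsets of $\Omega$, to those belonging to $d$. A subsequence of the solutions
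$\psi_{i}$ converges in $C^{2}_{\rm loc}(\Omega)$ to some $\psi$ with $\|\psi\|_{X}\le c_{0}$. The corresponding functions
$G_{i}$ in~\eqref{kernel} converge pointwise on $\Omega$ and are bounded by $C(1+r)$. By dominated convergence and the bounds
in~(iii), the $f_{d_{i}}$ converge locally smoothly to $\cS(\cM(\bar u)+\Gamma h^{-2}\psi)$. So $\psi$ solves~\eqref{fixed} for
$d$, and by uniqueness it is the solution constructed above. As the $u_{d_{i}}$ are uniformly Lipschitz, we conclude that
$u_{d_{i}}\to u_{d}$ and $f_{d_{i}}\to f_{d}$ locally uniformly on $\R^{4+\ell}$.

If (iv) were false, there would be $d_{i},d_{i}'$ with $\sup|d_{i}-d_{i}'|\to0$, and points $(x_{i},y_{i})$ at which
$|u_{d_{i}}-u_{d_{i}'}|+|f_{d_{i}}-f_{d_{i}'}|\ge c>0$. The $x_{i}$ are bounded, because $|u_{d}-r|+|f_{d}|\le C\eta\to0$ as
$r\to\infty$, uniformly in $d$. The construction commutes with translations in $y$, so we may take $y_{i}=0$. Along a
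subsequence, $d_{i}$ and $d_{i}'$ converge locally uniformly to the same element of $\cD$, and the previous paragraph gives a
contradiction.

This completes the proof of Theorem~\ref{ex}, and with it the proof of Theorem~\ref{main}.\qed

\begin{thebibliography}{BDG69}

\bibitem[BDG69]{BDG69}
E.~Bombieri, E.~De~Giorgi and E.~Giusti, \emph{Minimal cones and the Bernstein problem}, Invent. Math. \textbf{7} (1969),
243--268.

\bibitem[DP09]{DP09}
G.~De~Philippis and E.~Paolini, \emph{A short proof of the minimality of Simons cone}, Rend. Semin. Mat. Univ. Padova
\textbf{121} (2009), 233--241.

\bibitem[Fed69]{Fed69}
H.~Federer, \emph{Geometric measure theory}, Springer-Verlag, New York, 1969.

\bibitem[Fed70]{Fed70}
H.~Federer, \emph{The singular sets of area minimizing rectifiable currents with codimension one and of area minimizing flat
chains modulo two with arbitrary codimension}, Bull. Amer. Math. Soc. \textbf{76} (1970), 767--771.

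\bibitem[Fri58]{Fri58}
A.~Friedman, \emph{On the regularity of the solutions of non-linear elliptic and parabolic systems of partial differential
equations}, J. Math. Mech. \textbf{7} (1958), 43--59.

\bibitem[GT83]{GT83}
D.~Gilbarg and N.~Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer-Verlag, 1983.

\bibitem[HS26a]{HS26a}
A.~Halavati and L.~Spolaor, \emph{On cylindrical singularities of minimal hypersurfaces}, arXiv:2610.10754.

\bibitem[HS26b]{HS26b}
A.~Halavati and L.~Spolaor, \emph{Higher regularity and analyticity of $C^{1,\alpha}$ singular strata}, arXiv:2612.20558.

\bibitem[HS85]{HS85}
R.~Hardt and L.~Simon, \emph{Area minimizing hypersurfaces with isolated singularities}, J. Reine Angew. Math. \textbf{362}
(1985), 102--129.

\bibitem[H\"or90]{Hor90}
L.~H\"ormander, \emph{The analysis of linear partial differential operators I}, 2nd ed., Springer-Verlag, 1990.

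\bibitem[Liu21]{Liu21}
Z.~Liu, \emph{On a conjecture of Almgren: area-minimizing submanifolds with fractal singular sets}, arXiv:2110.13137.

\bibitem[Liu26]{Liu26}
Z.~Liu, \emph{On Simon's area-minimizing hypersurfaces with fractal singular sets}, arXiv:2609.31615.

\bibitem[Mor58]{Mor58}
C.~B. Morrey, \emph{On the analyticity of the solutions of analytic non-linear elliptic systems of partial differential
equations. I}, Amer. J. Math. \textbf{80} (1958), 198--218.

\bibitem[NV20]{NV20}
A.~Naber and D.~Valtorta, \emph{The singular structure and regularity of stationary varifolds}, J. Eur. Math. Soc. \textbf{22}
(2020), 3305--3382.

\bibitem[Sim95]{Sim95}
L.~Simon, \emph{Rectifiability of the singular sets of multiplicity 1 minimal surfaces and energy minimizing maps}, Surveys in
Differential Geometry \textbf{II} (1995), 246--305.

\bibitem[Sim23]{Sim23}
L.~Simon, \emph{Stable minimal hypersurfaces in $\R^{N+1+\ell}$ with singular set an arbitrary closed
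$K\subset\{0\}\times\R^{\ell}$}, Ann. of Math. (2) \textbf{197} (2023), 1205--1234.

\bibitem[Sz\'e21]{Sze21}
G.~Sz\'ekelyhidi, \emph{Minimal hypersurfaces with cylindrical tangent cones}, arXiv:2107.14786.

\bibitem[Tsi26]{Tsi26}
R.~Tsiamis, \emph{Mean curvature flows with prescribed singular sets}, arXiv:2604.14139.

\end{thebibliography}

\end{document}
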